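# Normal forms and moduli for smooth threefold flops and crepant divisor-to-curve contractions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown and Wemyss gave a list containing every smooth simple threefold flop, with undetermined repetitions in lengths at least three. We solve the isomorphism problem. We give short equations for the base singularities and decide exactly when two are isomorphic. Flops of lengths 3, 4, 5, 6 have exactly 2, 3, 7, 7 moduli. We also classify smooth simple crepant divisor-to-curve contractions, and prove the Katz–Morrison theorem and the Donovan–Wemyss conjecture for them.

## 1. Introduction

A *simple contraction* is a crepant projective birational morphism $\pi\colon X\to\operatorname{Spec}R$, where $R$ is a complete local compound Du Val $\mathbb C$-algebra, $X$ is regular, and the reduced closed fibre is $C\cong\mathbb P^1$. We call it a *flop* if $R$ is an isolated singularity, and *divisorial* otherwise. Its *length* $\ell\le6$ is the multiplicity of the closed fibre along $C$.

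### Previous results

Katz and Morrison [KM] showed that the length of a flop determines the type of its general hyperplane section. Flops of length 1 were classified by Reid [Re], and those of length 2 by Brown and Wemyss [BW2]. They have no moduli. Examples of every length appear in [Ka, CDSV].

The best result for $\ell\ge3$ is that of Brown and Wemyss [BW1, Theorems 1.3 and 1.4]. Using the solution of the Donovan–Wemyss conjecture [JKM], they list potentials and gluings that realise every flop. They also exhibit one continuous parameter in each length $\ell\ge3$. They point out that their list contains hidden isomorphisms, and they leave open the equations of $R$ and the dimension of the moduli [BW1, §1.7].

In the divisorial case they classify the contraction algebras and prove that $\ell\le3$. They leave open the analogues of Katz–Morrison and Donovan–Wemyss, and the uniqueness of their length 3 example [BW1, §1.6].

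Related recent work treats realisation of potentials [Pa, Bi], and centres and deformations of contraction algebras [KP]. To my knowledge it settles none of these questions.

### New results

Put $S=\mathbb C[[x,y,z]]$, with maximal ideal $\mathfrak m$, and $R_F=S[[t]]/(t^2-F)$. Set
$$F_\infty=x^5-3x^2yz+xy^3+z^3,\qquad F_*=\tfrac13z^3+\tfrac12x^2z^2+\tfrac15y^5 .$$
For $e\ge3$, let $M_e$ be the unique monomial of the form $x^j$, $x^jy$ or $x^jz$ that has weight $e$ for the weights $(3,4,5)$.

**Theorem A.** *A simple contraction is determined up to isomorphism by its base ring. The bases of flops of length $\ell\ge3$ are exactly the rings $R_F$ for the following polynomials, labelled by length.*

* **(3a)** $z^3+x^2y^2+y^4+x^3z+a_1x^2yz+a_2x^5$.
* **(3b)** $F_\infty+M_m+a_1M_{m+1}+a_2M_{m+2}$, *with $m\ge16$ even.*
* **(4)** $z^3+xy^2z+x^5+y^5+a_1x^4y+a_2x^3y^2+a_3x^4y^2+a_4x^4z$, *where $a_3=0$ unless $5a_2=2a_1^2$.*
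* **(5)** $F_*+\frac15x^5y+\frac14a_1x^4y^2+\frac13a_2x^3y^3+\frac12a_3x^2y^4+\frac12a_4y^2z^2+a_5xy^3z+b_1x^4y^3+b_2y^3z^2+b_3x^3y^4+b_4x^4y^4$, *subject to condition $(*)$ below.*
* **(6)** $F_*+\lambda x^4y^2+\lambda^2x^7+a_1y^2z^2+a_2x^3y^3+a_3xy^3z+a_4x^6y+a_5y^3z^2+a_6x^7y$, *with $\lambda\ne0$.*

*Two distinct polynomials in this list give isomorphic rings precisely when they are related as follows:*

* *in (3a), by $(a_1,a_2)\mapsto(-a_1,a_2)$;*
* *in (3b), with the same $m$, by $a_i\mapsto\zeta^ia_i$ where $\zeta^{m-15}=1$;*
* *in (4), by $a_i\mapsto\zeta^ia_i$ where $\zeta^5=1$.*

To state the condition in (5), put
$$\begin{aligned}
\xi_1&=\tfrac12a_1+4a_2-6a_4-\tfrac{15}4a_1^2,\\
\xi_2&=a_2+4a_4-16a_5-\tfrac{15}2a_1a_4,\\
\xi_3&=4a_2+9a_3+a_5-a_1^2-6a_1a_4-\tfrac{15}2a_1a_2,\\
\varepsilon&=14a_5-a_3+a_1a_4-\tfrac{45}2a_1a_5,\\
\xi_4&=(32-150a_1)b_1-42b_2+42b_3+\tfrac15\varepsilon^2 .
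\end{aligned}$$

$(*)$ *If some $\xi_i$ is nonzero, and $i$ is the least such index, then $b_i=b_4=0$.*

Thus the number of moduli is **2, 3, 7, 7** in lengths 3, 4, 5, 6. Flops of length six are in bijection with $\mathbb C^*\times\mathbb C^6$. The simplest bases of lengths 4, 5 and 6 are
$$t^2=z^3+xy^2z+x^5+y^5,\qquad t^2=z^3+x^2z^2+y^5+x^5y,\qquad t^2=z^3+x^2z^2+y^5+x^4y^2+x^7 .$$

**Theorem B.** *The bases of divisorial simple contractions are exactly the following pairwise non-isomorphic rings $R_F$.*

* $\ell=1$: $F=yz$.
* $\ell=2$: $F=xy^2+z(z+x^k)^2$ *with $1\le k\le\infty$, where $x^\infty=0$.*
* $\ell=3$: $F=F_\infty$.

*Their general hyperplane sections have types $A_1$, $D_4$, $E_6$ respectively. Two divisorial simple contractions are isomorphic if and only if their contraction algebras are isomorphic.*

The examples in Theorem B are known [BW1, BW2]. What is new is that there are no others. In particular the length 3 example is unique, and the singular curve is smooth when $\ell\le2$, as predicted in [BW1].

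### Method

The classification is commutative, and uses neither the list in [BW1] nor [JKM]. We start from the description of contractions by arcs in a Cartan space [Pi, KM]. Root valuations along such arcs are also used in [Bi, KP]. The new step is to rescale the arc. This identifies the leading terms of the equation without computing any Weyl group invariant. We then apply Arnold's elimination method [Ar], together with Gorenstein duality in length five.

## 2. Arcs

Let $\Phi$ be an irreducible ADE root system, with Cartan space $\mathfrak h$, Weyl group $W$ and Coxeter number $n_\Phi$. The corresponding Du Val singularity $t^2=g(y,z)$ has a weighted homogeneous semiuniversal deformation
$$\mathcal Y_h:\quad t^2=g+\sum_i f_i(h)\,m_i .$$
The monomials $m_i$ form a basis of the Milnor algebra of $g$. The $f_i$ are homogeneous generators of $\mathbb C[\mathfrak h]^W$, and the one of top degree $n_\Phi$ multiplies the monomial $1$.

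Write $\Phi_h$ for the set of roots vanishing on $h$. The stabiliser of $h$ in $W$ is $W(\Phi_h)$.

Let $\sigma$ act on Puiseux series by $x^r\mapsto e^{2\pi ir}x^r$. An *arc* is an $\mathfrak h$-valued Puiseux series $\gamma$ of positive valuation with $\sigma\gamma\in W\gamma$. It defines
$$F_\gamma=g+\sum f_i(\gamma)m_i\in S,\qquad R_\gamma=R_{F_\gamma}.$$
Write $\gamma_\Psi$ for its orthogonal projection to the span of a subsystem $\Psi$. The only common zero of the $f_i$ is $0$, so
$$\operatorname{val}\gamma=\min_i\ \operatorname{ord}f_i(\gamma)/\deg f_i. \tag{1}$$
In particular, $R_\gamma$ is regular if and only if $\operatorname{val}\gamma=1/n_\Phi$.

We use the following standard results.

**(F1)** [Sl, §6.5; KM]. The singular points of $\mathcal Y_h$ correspond to the irreducible components $\Psi$ of $\Phi_h$. At such a point, the family is the pullback of the semiuniversal deformation of type $\Psi$ along orthogonal projection.

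**(F2)** [Re; Pi; KM, Theorems 1 and 3]. Mark one simple root, and let $\Delta$ be the subsystem generated by the others. An arc with $\sigma\gamma\in W(\Delta)\gamma$ defines a crepant partial resolution $X\to\operatorname{Spec}R_\gamma$ with reduced closed fibre $\mathbb P^1$. Its length is the coefficient of the marked root in the highest root. Along the closed fibre, the only possible singularities of $X$ are the $R_{\gamma_\Psi}$ for the components $\Psi$ of $\Delta$. Every simple contraction arises in this way, with $x=0$ a general hyperplane section.

**(F3)** [KM, Main Theorem]. For a flop of length $1,\dots,6$, the general hyperplane section has type $A_1,D_4,E_6,E_7,E_8,E_8$ respectively.

**(F4)** [Te]. The order of the discriminant along $\gamma$ is $\mu(F_\gamma)+\mu(g)$, where $\mu$ is the Milnor number. Hence
$$\mu(F_\gamma)=\sum_{\alpha\in\Phi}\operatorname{val}\alpha(\gamma)-\operatorname{rank}\Phi .$$
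The singularity is isolated exactly when no root vanishes on $\gamma$.

We also use uniqueness in the splitting lemma [GP]. In particular, for $F,F'\in\mathfrak m^3$, we have $R_F\cong R_{F'}$ if and only if $F$ and $F'$ are *contact equivalent*: $F'=U\cdot\phi(F)$ for a unit $U$ and an automorphism $\phi$ of $S$.

**Lemma 2.1.** *A simple contraction is determined up to isomorphism by $R$.*

*Proof.* In the flop case, $\operatorname{Cl}R=\mathbb Z$ and there are two small resolutions, exchanged by $t\mapsto-t$ [Ko].

In the divisorial case, the exceptional prime divisors are exactly the crepant divisors over $R$, since $X$ is regular. Their sum $D$ satisfies $D\cdot C<0$ by the negativity lemma. Hence $X=\operatorname{Proj}\bigoplus_n\pi_*\mathcal O(-nD)$, which depends only on $R$. ∎

**Lemma 2.2.** *(F3) also holds for divisorial simple contractions.*

*Proof.* Present the contraction by an arc in the affine space $\mathfrak h/W(\Delta)$. Choose a polynomial arc that agrees with it modulo $x^7$ and is not contained in the discriminant. Regularity of $X$ depends only on the first-order terms, so the new arc gives a flop of the same length.

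The two base equations agree modulo $\mathfrak m^7$. The singularities in (F3) are determined by their 6-jets, so the general hyperplane sections have the same type. ∎

For $\ell\ge2$ we therefore need only the following data. The last three columns are explained below.

**Table 1.**

| $\ell$ | $\Phi$ | $\Delta$ | $g$ | $k$ | $(w_x,w_y,w_z)$ | $d$ |
|---|---|---|---|---|---|---|
| 2 | $D_4$ | $3A_1$ | $z^3+y^2z$ | 2 | $(1,1,1)$ | 3 |
| 3 | $E_6$ | $2A_2+A_1$ | $z^3+y^4$ | 3 | $(3,3,4)$ | 12 |
| 4 | $E_7$ | $A_3+A_2+A_1$ | $z^3+y^3z$ | 4 | $(2,2,3)$ | 9 |
| 5 | $E_8$ | $A_4+A_3$ | $z^3+y^5$ | 5 | $(5,6,10)$ | 30 |
| 6 | $E_8$ | $A_4+A_2+A_1$ | $z^3+y^5$ | 5 | $(5,6,10)$ | 30 |

Call $\gamma$ *admissible* if, after conjugation by $W$, we have $\sigma\gamma\in W(\Delta)\gamma$ and its projection to each component $A_{j-1}$ of $\Delta$ has valuation $1/j$. By (F2), (1) and Lemma 2.2, the bases of simple contractions are exactly the $R_\gamma$ with $\gamma$ admissible.

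The valuation condition says that the characteristic polynomial of the projection is Eisenstein. Put $\zeta_j=e^{2\pi i/j}$ and $\rho_j=(1,\zeta_j,\dots,\zeta_j^{j-1})$. After conjugation, an admissible arc has the following form.

* Its $A_{j-1}$-component is a series in $x^{1/j}$ beginning with a nonzero multiple of $x^{1/j}\rho_j$.
* Its component orthogonal to $\Delta$ is a series in $x$.
* $\sigma\gamma=w_\Delta\gamma$, for a fixed Coxeter element $w_\Delta$ of $W(\Delta)$.

Give $x,y,z$ the weights in Table 1. They are chosen so that $g$ and every $x^{\deg f_i/k}m_i$ have weight $d$. Call $F$ a *model* of $\gamma$ if, up to rescaling the variables and the equation, it is obtained from $F_\gamma$ by a coordinate change that fixes $x$ and preserves the weight filtration.

**Lemma 2.3 (rescaling).**

1. *$\operatorname{val}\gamma\ge1/k$ if and only if $F_\gamma$ has no term of weight less than $d$.*
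2. *Suppose $F$ has initial form $F_0$ of weight $d$, and $F_0(0,y,z)=g$ up to rescaling. Then $F$ is a model of such an arc.*
3. *Let $F$ be a model of $\gamma=x^{1/k}h+\cdots$, and put*
$$\widehat F=s^{-d}F(s^{w_x},s^{w_y}y,s^{w_z}z).$$
*The fibre $s=0$ of $t^2=\widehat F$ is isomorphic to $\mathcal Y_h$. At its singular point belonging to $\Psi\subset\Phi_h$, the total space is the threefold of the arc $x^{-1/k}\gamma_\Psi$. This arc is taken with parameter $s$, where $x=s^{w_x}$.*

*Proof.* Part 1 follows from (1).

For part 2, temporarily increase the weight of $x$ by one, so that $g$ becomes the initial form. Successively remove terms $x^j(pg_y+qg_z)$ by $y\mapsto y-x^jp$, $z\mapsto z-x^jq$. These substitutions preserve the original filtration. The limit is $g+\sum\varphi_i(x)m_i$ with $\varphi_i(0)=0$.

For part 3, homogeneity gives $\widehat{F_\gamma}=g+\sum f_i(x^{-1/k}\gamma)m_i$, so (F1) applies. A filtered coordinate change fixing $x$ induces an automorphism of $\mathbb C[y,z][[s]]$. The statement therefore holds for every model. ∎

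## 3. Recognising the base

Write $[M]$ for the coefficient of a monomial $M$ in $F$.

**Proposition 3.1.** *A ring is the base of a simple contraction of length $\ell\ge3$ if and only if it is isomorphic to $R_F$, where $F=F_0+(\text{terms of higher weight})$ satisfies a row of Table 2 with that length.*

**Table 2.**

| row | weights | $F_0$ | condition | $\mu$ |
|---|---|---|---|---|
| 3a | $(3,3,4)$ | $z^3+x^2y^2+y^4$ | $[x^3z]\ne0$ | 19 |
| 3b | $(3,4,5)$ | $F_\infty$ | $\mu$ is odd or infinite | |
| 4 | $(2,2,3)$ | $z^3+xy^2z$ | $[x^5][y^5]\ne0$ | 27 |
| 5 | $(5,6,10)$ | $F_*$ | $[x^5y]\ne0$ | 41 |
| 6 | $(5,6,10)$ | $F_*$ | no terms of weight 31, and $[x^4y^2][x^7]\ne0$ | 43 |

*Moreover, if $F=F_\infty+cM_m+(\text{higher weight})$ with $m>15$ and $c\ne0$, then $\mu=m+7$.*

*Proof.* By Lemma 2.3, it suffices to translate admissibility of $\gamma=x^{1/k}h+\cdots$ into conditions on a model $F$. Choose $w\in W$ with $\sigma\gamma=w\gamma$. Then $wh=\zeta_kh$, so $w$ preserves $\Phi_h$. Only the invariants of degree divisible by $k$ contribute to the initial form of $F_\gamma$.

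**Lengths 5 and 6.** In both cases $\Delta\subset A_4+A_4'$, where $A_4'$ is the orthogonal complement of the component $A_4$ of $\Delta$.

The initial form of $F_\gamma$ is $z^3+y^5+px^4z+qx^6$. For $h\ne0$, the surface $\mathcal Y_h$ is singular exactly when $z^3+pz+q$ has a double root. It then has one singular point, of type $A_4$. These pairs $(p,q)$ form a single $\mathbb C^*$-orbit. Since $\rho_5$ is orthogonal to $A_4'$, this is the orbit of $\rho_5$, and $\Phi_{\rho_5}=A_4'$.

Thus $\gamma$ has a model with initial form $F_*$ exactly when $h\in\mathbb C^*\rho_5$ up to conjugacy. This holds for admissible arcs, and we now assume it.

Then $w\in W(A_4)\times W(A_4')$. The projection $\gamma_{A_4'}$ has valuation greater than $1/5$, so its characteristic polynomial is
$$P(x,Y)=Y^5+p_2Y^3+p_3Y^2+p_4Y+p_5,\qquad p_i\in(x),\quad p_5\in(x^2).$$
Let $c_1,c_2,c_5$ be the coefficients of $xY$, $xY^2$, $x^2$ in $P$. The Newton polygon gives the following criteria.

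* Admissibility in length 5 means that $P$ has an Eisenstein quartic factor. Equivalently, $c_1\ne0$.
* Admissibility in length 6 means that $P$ is a product of Eisenstein factors of degrees 3 and 2. Equivalently, $c_1=0$ and $c_2c_5\ne0$.

By Lemma 2.3, the germ $t^2=\widehat F$ is a suspension of the plane curve
$$s^{-5}P(s^5,sY)=Y^5+c_1sY+c_2s^2Y^2+c_5s^5+O(6).$$
The first criterion says that this curve is a node. The second says that it is a union of two ordinary cusps with distinct tangents.

On the other hand, remove $x^3yz$ from $F$ by a substitution $z\mapsto z+cxy$, which does not change $[x^5y]$. Splitting off $z^2$ from $\widehat F$ leaves
$$\tfrac15y^5+[x^5y]\,sy+[x^4y^2]\,s^2y^2+[x^7]\,s^5+O(6).$$
This is a node exactly when $[x^5y]\ne0$. It is a union of two such cusps exactly when $[x^5y]=0$ and $[x^4y^2][x^7]\ne0$. In the latter case, a substitution $x\mapsto x+cy$ removes the remaining monomial $xyz^2$ of weight 31 and preserves these conditions.

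This gives rows 5 and 6. By (F4), the Milnor numbers are $\frac{220}5+\frac{20}4-8=41$ and $\frac{220}5+\frac{18}3+\frac22-8=43$.

**Length 4.** The initial form of $F_\gamma$ is $z^3+z(y^3+px^2y+qx^3)$. For $h\ne0$, the singularities of $\mathcal Y_h$ are $3A_1$ or $D_4+A_1$. The second case occurs when the cubic has a double root, and forms a single $\mathbb C^*$-orbit. It is the orbit of $\rho_4$, because $\Phi_{\rho_4}$ contains $A_2$.

No root of $D_4$ is orthogonal to an $A_2$ inside it. So the component $A_2$ of $\Delta$ lies in $D_4$, and the component $A_1$ of $\Delta$ is the other component of $\Phi_{\rho_4}$.

We may therefore assume $h\in\mathbb C^*\rho_4$ and take a model with initial form $z^3+(x+y)y^2z$. We claim that $\gamma$ is admissible if and only if
$$\operatorname{val}\gamma_{D_4}=\tfrac13,\qquad\operatorname{val}\gamma_{A_1}=\tfrac12. \tag{2}$$
Necessity follows from the form of an admissible arc.

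Conversely, assume (2). Since $x=s^2$, the arc $x^{-1/4}\gamma_{D_4}$ has $s$-valuation $1/6$. Its leading coefficient is therefore killed by the $D_4$-invariants of degrees $2,4,4$. Nonzero vectors with this property are regular, and form one orbit of $\mathbb C^*\times W(D_4)$. By the necessity of (2), this orbit contains $\rho_3$. After conjugation, the leading coefficient is thus a multiple of $\rho_3$.

Now $w$ and $w_\Delta$ both multiply $\rho_4,\rho_3,\rho_2$ by $\zeta_4,\zeta_3,\zeta_2$ respectively. No root vanishes on all three vectors. Hence $w=w_\Delta$, and $\gamma$ is admissible.

By (1) and Lemma 2.3, condition (2) says that $t^2=\widehat F$ is smooth at both singular points of its central fibre. Equivalently, the weight 10 part of $F$ is nonzero at $(1,0,0)$ and $(1,-1,0)$. Taking $x+y$ as the new $x$ gives row 4. Here $\mu=\frac{100}4+\frac{24}3+\frac22-7=27$.

**Length 3.** Use the subsystem $3A_2\subset E_6$, with three triples of coordinates $\lambda_i,\lambda_i',\nu_i$, each summing to zero. The roots are the differences within each triple, together with the $\pm(\lambda_i+\lambda_j'+\nu_l)$. The subsystem $\Delta$ consists of the first two copies of $A_2$ and $\pm(\nu_1-\nu_2)$.

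An admissible arc has $h=(c\rho_3,c'\rho_3,0)$ with $cc'\ne0$. If $c^3+c'^3\ne0$, then $\Phi_h$ is the third $A_2$. Otherwise we may renumber so that $c'=-c$, and then $\Phi_h$ is
$$\Psi=\{\nu_i-\nu_j,\ \pm(\lambda_i+\lambda_i'+\nu_l)\}\cong D_4.$$

The initial form of $F_\gamma$ is $z^3+q(x,y)$, with $q$ a quartic. Double roots of $q$ give $A_2$ points of $\mathcal Y_h$, and a triple root gives a $D_4$ point. We need only consider two cases.

*Case 1: $q$ has one double root and two simple roots.* Conjugate so that $\Phi_h$ is the third $A_2$. Then $w^2$ preserves each of the three copies of $A_2$. Since $\operatorname{Aut}(A_2)=W(A_2)\times\{\pm1\}$, we get $w^4\in W(A_2)^3$. As $w^4h=wh$, also $w\in W(A_2)^3$.

The first two components of $h$ are nonzero. The third component of $\gamma$ has characteristic polynomial $Y^3+p_2Y+p_3$, with $p_2\in(x)$ and $p_3\in(x^2)$. So admissibility means $p_2'(0)\ne0$.

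By Lemma 2.3, this says that $t^2=\widehat F$ has an ordinary double point. Put the double root of $q$ at $y=0$. The quadratic part of $\widehat F$ is $[x^2y^2]\,y^2+[x^3z]\,sz$, so the condition is $[x^3z]\ne0$. A substitution $x\mapsto x+cy$ and rescaling give row 3a. Here $\mu=\frac{66}3+\frac62-6=19$.

*Case 2: $q$ has a triple root.* These quartics form one $\mathbb C^*$-orbit. We may assume that $h$ is a multiple of $(\rho_3,-\rho_3,0)$, and that $q=xy^3+y^4$. Then
$$\widehat F=[x^3z]\,sz+z^3+y^3+[x^2yz]\,syz+[x^5]\,s^3+O(4).$$
This is contact equivalent to $F_\delta$ for the $D_4$-arc $\delta=x^{-1/3}\gamma_\Psi$, where $x=s^3$.

If $\gamma$ is admissible, then
$$\delta=s^{1/2}h_1+\cdots,\quad\text{with $h_1$ a nonzero multiple of a root of $\Psi$.} \tag{3}$$
The condition on $h_1$ is equivalent to $\Psi_{h_1}=3A_1$. By Lemma 2.3 for $D_4$, condition (3) holds exactly when $\widehat F$ has multiplicity three and its tangent cubic is a triangle. In coefficients, this says
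$$[x^3z]=0,\qquad [x^2yz]^3=-27[x^5]\ne0.$$
After rescaling, it says exactly that $F$ has initial form $F_\infty$ for the weights $(3,4,5)$. Conversely, any series with that initial form is brought into the present case by a substitution $x\mapsto x+cy$.

Assume (3). Conjugate by $W(\Psi)$ so that $h_1$ is a multiple of $\nu_1-\nu_2$. Then $\Psi_{h_1}=\{\pm\beta_1,\pm\beta_2,\pm\beta_3\}$, where $\beta_i=\lambda_i+\lambda_i'+\nu_3$. The elements $w$ and $w_\Delta$ agree on $h$ and $h_1$. Hence $w=w_\Delta u$, with $u$ in the group $(\mathbb Z/2)^3$ generated by the reflections in the $\beta_i$.

The element $w_\Delta$ permutes the $\beta_i$ cyclically. So the $\beta_i(\gamma)$ have a common valuation $v$, and
$$\sigma^3\beta_i(\gamma)=\det(u)\,\beta_i(\gamma).$$
If $v=\infty$, then $\sigma\gamma=w_\Delta\gamma$. If $3v\in\mathbb Z$, then $\det u=1$, so $w$ is conjugate to $w_\Delta$ by an element of $(\mathbb Z/2)^3$. In both cases $\gamma$ is admissible. Conversely, an admissible arc has $\beta_i(\gamma)\in\mathbb C[[x^{1/3}]]$.

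By (F4),
$$\mu=\tfrac{48}3+\tfrac{18}2+6v-6=19+6v.$$
So admissibility means that $\mu$ is odd or infinite. This is row 3b.

Finally, let $F=F_\infty+cM_m+\cdots$, and substitute $x\mapsto x+c'y$ to reach the present case. Blow up the origin of the surface $\widehat F=0$. By Lemma 2.3 for $D_4$, the germs at the vertices of the triangle are $YZ=s^{6v-3}$.

Directly, near $(s,y,z)=(0,1,1)$ the blow-up has equation
$$F_\infty(1+c'sy,y,z)+s^{m-15}\cdot(\text{unit})=0.$$
The first summand is singular along a smooth curve transverse to $s=0$, with nondegenerate transverse Hessian. So this germ is $YZ=s^{m-15}$. Hence $6v-3=m-15$, and $\mu=m+7$. ∎

## 4. Normal forms

### 4.1 Reduction to linear algebra

Fix a row of Table 2, and let $d$ be the weight of $F_0$.

**Lemma 4.1.** *A contact equivalence between two series with initial form $F_0$ preserves the weight filtration. Its associated graded coordinate change is diagonal.*

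*Proof.* Both series have cubic part proportional to $z^3$, so $\phi(z)\in\mathbb Cz+\mathfrak m^2$. In every row, elements of $\mathfrak m^2$ have weight at least $w_z$. This proves the first assertion when $w_x=w_y$.

In the other rows, set $z=0$ and compare terms of lowest ordinary degree. These are $y^3(x+cy)$ in row 3b, and $\frac15y^5$ in rows 5 and 6. It follows that $\phi(y)$ has no linear term in $x$, as required.

The graded change preserves $F_0$ up to a scalar. In row 3b every graded change is diagonal. In the other rows it preserves, up to a scalar, $y^2(x^2+y^2)$, or $xy^2$, or $z^2(2z+3x^2)$. Each of these forces it to be diagonal. ∎

Let $\mathfrak k$ be the space of operators $\theta=\theta_0+\theta_x\partial_x+\theta_y\partial_y+\theta_z\partial_z$ of positive weight. The contact transformations with trivial associated graded form the pro-unipotent group $K=\exp\mathfrak k$. It remains to classify the $K$-orbits, and then to divide by the diagonal symmetries of $F_0$.

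Define the *order* of a monomial of weight greater than $d$ to be its weight, with one exception: in rows 5 and 6, give $x^j$ order $5j-\frac52$. Every $\theta\in\mathfrak k$ strictly raises order. Indeed, in those rows the operators that can turn another monomial into a power of $x$ are $x^i\partial_y$ and $x^i\partial_z$, and these have weight at least 4 when they lie in $\mathfrak k$.

Let $V_e$ be the span of the monomials of order $e$. Let $T_e\subset V_e$ consist of the order $e$ parts of those $\theta F$ that have order at least $e$. It depends only on the terms of $F$ of order less than $e$.

**Lemma 4.2.** *Choose successively a complement $N_e$ to $T_e$ in $V_e$, depending on the lower-order terms. Each $K$-orbit contains exactly one series whose order $e$ part lies in $N_e$ for every $e$.*

*Proof.* The series $\exp(\theta)F-F$ has the same initial form as $\theta F$. Existence follows by successive elimination. The process converges in each case below, because for large $e$ the operators used have weight at least $e$ minus a constant.

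If two distinct series in normal form were equivalent, the initial form of their difference would lie in $T_e\cap N_e=0$. ∎

Write $J(F)$ for the Jacobian ideal and $J_0=J(F_0)$. Let $E$ be the weighted Euler field, and put
$$\Lambda=(E-d)F,\qquad\mathfrak z=\{\theta\in\mathfrak k:\theta F_0=0\}.$$
Then $\mathfrak kF_0=(J_0)_{>d}$. The space $\mathfrak z$ is the direct sum of $\mathfrak m(E-d)$ and the positive-weight vector fields killing $F_0$. Splitting $\mathfrak z$ off from $\mathfrak k$ gives the following observation.

**(O)** In rows 3a, 3b and 4 we have $T_e\supset(J_0)_e$. If $F-F_0$ has weight at least $m$ and $\mathfrak z$ has weight at least $n$, then equality holds for $e<m+n$.

The coefficients named in Table 2 are unchanged by $K$-equivalence, where in row 6 we compare series without terms of weight 31. To see this, note that $\mathfrak z$ has no element of weight one, as shown in each case below. So the part of weight $d+1$ (or 32 in row 6) changes only by an element of $J_0$. No element of $J_0$ involves the named monomials.

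For $[x^7]$, restrict the transformed series to the $x$-axis. There $\phi(y)=O(x^2)$ and $\phi(z)=O(x^3)$. Only $x^6$, $x^5y$ and $x^4z$ could alter this coefficient, and all three are absent.

### 4.2 Row 3a

Rescale so that $[x^3z]=1$. The only nontrivial diagonal symmetry that remains is $y\mapsto-y$.

Here $J_0=(z^2,\,xy^2,\,x^2y+2y^3)$. Above weight 12, the quotient $S/J_0$ has basis
$$x^2yz,\qquad x^jz\ (j\ge3),\qquad x^j\ (j\ge5).$$
A vector field killing $F_0$ has $\theta_z\in(xy^2,x^2y+2y^3)$. In weight less than 5 it is therefore a multiple of $(x^2+2y^2)\partial_x-xy\partial_y$. So $\mathfrak z$ has weight at least 3, and (O) gives $T_e=(J_0)_e$ for $e\le15$.

For $F$ as in (3a), the series
$$x^j\Lambda\quad(j\ge1),\qquad x^j\big((x^3+a_1x^2y)F_z-3z\Lambda\big)\quad(j\ge0)$$
have initial forms $x^{j+3}z$ and $x^{j+6}$ modulo $J_0$. Hence $T_e=V_e$ for $e\ge16$. This gives (3a).

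### 4.3 Row 3b

The ideal of the curve $(s^3,s^4,s^5)$ is $\mathfrak p=(A,B,C)$, where
$$A=xz-y^2,\qquad B=x^3-yz,\qquad C=x^2y-z^2.$$
We have $J_0=(5xB-yA,\ xA,\ C)$, and there are identities
$$zA-yB+xC=0,\qquad x^2A-zB+yC=0.$$
Modulo $J_0$ these give $C=xA=zB=0$, $yA=5xB$ and $zA=yB$. It follows that $\mathfrak p/J_0$ is spanned by $A,B,yA,zA$, all of weight at most 13. Thus $V_e=(J_0)_e\oplus\mathbb CM_e$ for $e>15$.

The vector fields of weight 1 are spanned by $y\partial_x,z\partial_y,x^2\partial_z$. They send $F_\infty$ to
$$5x^4y-6xy^2z+y^4,\qquad 3xy^2z-3x^2z^2,\qquad 3x^2z^2-3x^4y.$$
Those of weight 2 are spanned by $z\partial_x,x^2\partial_y,xy\partial_z$. They send $F_\infty$ to
$$5x^4z-6xyz^2+y^3z,\qquad 3x^3y^2-3x^4z,\qquad 3xyz^2-3x^3y^2.$$
Both triples are linearly independent, so $\mathfrak z$ has weight at least 3.

Elimination ends either at $F_\infty$, or at a first surviving term $cM_m$. In the second case, (O) gives $T_e=(J_0)_e$ for $e\le m+2$. The series $M_{e-m}\Lambda$ shows that $T_e=V_e$ for $e\ge m+3$.

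The diagonal symmetries are $(\zeta^3,\zeta^4,\zeta^5)$ with $\zeta\in\mathbb C^*$. They multiply $[M_e]$ by $\zeta^{e-15}$. By Proposition 3.1, the resulting polynomial defines a flop exactly when $m$ is even. This gives (3b). It also shows that $F_\infty$ is the only non-isolated member of this row.

### 4.4 Row 4

Rescale so that $[x^5]=[y^5]=1$. The remaining diagonal symmetries are $(\zeta,\zeta^2,1)$ with $\zeta^5=1$.

Here $J_0=(y^2z,\,xyz,\,3z^2+xy^2)$. Above weight 9, the quotient $S/J_0$ has as basis the monomials $x^j,\ x^jy,\ x^jy^2,\ y^j,\ x^jz$ of those weights. The monomials $x^2y^3$ and $xy^4$ lie in $J_0$.

A vector field killing $F_0$ has $\theta_z\in yz\cdot(x,y)$. So in weights at most 3, the space $\mathfrak z$ consists of the combinations of $E-9$ and $y\partial_y-2x\partial_x$ with coefficients in $\mathfrak m$. By (O), $T_e=(J_0)_e$ for $e=10,11$.

Let $q=x^5+y^5+a_1x^4y+a_2x^3y^2$ be the weight 10 part of $F$. The images of $q$ under the two operators span $\langle xq_x,yq_y\rangle$. Thus $T_{12}/(J_0)_{12}$ is spanned by $x^2q_x,\ xyq_x,\ xyq_y,\ y^2q_y$. In the basis $x^6,x^5y,x^4y^2,y^6$, these are the rows of
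$$\begin{pmatrix}5&4a_1&3a_2&0\\0&5&4a_1&0\\0&a_1&2a_2&0\\0&0&a_1&5\end{pmatrix}.$$
The determinant is $50(5a_2-2a_1^2)$. When it vanishes, $x^4y^2$ spans a complement.

For $e\ge13$, multiply $xq_x$ successively by $x^jz,\ x^jy^2,\ x^jy,\ x^j$, and multiply $yq_y$ by $y^j$. This gives $T_e=V_e$, and proves (4).

### 4.5 Row 6

In rows 5 and 6 we have $J_0=(y^4,\,xz^2,\,z^2+x^2z)$. A basis of $S/J_0$ is
$$y^i\cdot\{z,\ xz,\ z^2,\ x^j\ (j\ge0)\},\qquad0\le i\le3. \tag{4}$$
A vector field killing $F_*$ has $\theta_y\in(xz^2,z^2+x^2z)$. In weight less than 14 it is therefore a multiple of
$$\eta=(z+x^2)\partial_x-xz\partial_z.$$
Consequently
$$\mathfrak z_{\le9}=\langle\, x(E-30),\ y(E-30),\ \eta\,\rangle. \tag{5}$$
The diagonal symmetries are $(\zeta^5,\zeta^6,\zeta^{10})$ with $\zeta\in\mathbb C^*$. They multiply a coefficient of weight $30+j$ by $\zeta^j$.

In row 6, exactly one such symmetry makes $[x^7]=[x^4y^2]^2$. Let $F$ be as in family (6). Then $T_e\supset(J_0)_e$. Put
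$$H=2\lambda x^4+2a_1z^2+3y(a_2x^3+a_3xz).$$
Then $\Lambda=y^2H+(\text{weight}\ge35)$ and $F_y=y^4+yH+(\text{weight}\ge30)$. Modulo $J_0$, we obtain the following further initial forms.

* The monomial multiples of $\Lambda$ give $x^jy^2$ and $x^jy^3$ for $j\ge5$, and also $\lambda x^4y^3+a_1y^3z^2$.
* The series $HF_y-y^2\Lambda=yH^2+(\text{order}\ge47)$ and its multiples give $x^jy$ for $j\ge8$.
* We have
$$\eta F-2x\Lambda=(4\lambda x^3y^2z-6a_1xy^2z^2)-3\lambda^2x^8+(\text{order}\ge38).$$
The bracket lies in $J_0$. Cancelling it with an operator of weight 7 leaves the initial form $-3\lambda^2x^8$. Multiples of this series give $x^j$ for $j\ge8$.

By (4), what remains is spanned by
$$x^5y,\quad x^4y^2,\quad y^2z^2,\quad x^7,\quad x^3y^3,\quad xy^3z,\quad x^6y,\quad y^3z^2,\quad x^7y.$$
All of these have order at most 41.

There are no further initial forms in this range. Indeed, $\mathfrak z_{\ge10}F$ and $\mathfrak k_{\ge12}F$ have order at least 42. So (5) gives
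$$\sum_{e\le41}\dim T_e\le3+\sum_{30<e\le41}\dim(J_0)_e.$$
We have already found three additional forms, namely $x^5y^2$, $x^8$ and $\lambda x^4y^3+a_1y^3z^2$. This proves the normal form (6).

### 4.6 Row 5

Exactly one diagonal symmetry makes $[x^5y]=\frac15$. Let $F$ be as in family (5), without imposing $(*)$. Put
$$\xi=\xi_1x^4y^3+\xi_2y^3z^2+\xi_3x^3y^4,\qquad\omega=x^4y^4.$$

**Step 1: the evident initial forms.** For $j\ge7$, the series $x^{j-5}F_y$ has initial form $\frac15x^j$. Thus $T_e=V_e$ for non-integral $e$.

Let $\mathfrak k'=\{\theta\in\mathfrak k:\theta_y\in(y,z)\}$. Then $\mathfrak k'F\subset(y,z)$, and only $\mathfrak k'$ is needed to compute $T_e$ for integral $e$. The space $\mathfrak k'F_*$ is the part of weight greater than 30 of
$$J'=(xz^2,\ z^2+x^2z,\ y^5,\ y^4z).$$
The multiples of $\Lambda$ give all monomials in $x^5y\,\mathfrak m$. What remains is spanned by the ten monomials added to $F_*$ in family (5). All of them except $\omega$ have weight at most 39.

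By (5), the source of the linear map
$$\mathfrak k'_{\le9}\longrightarrow S/(\text{weight}\ge40),\qquad\theta\mapsto\theta F, \tag{6}$$
has dimension $3+\sum_{30<e\le39}\dim J'_e$. The initial forms $x^6y$ and $x^5y^2$ account for two of the three extra dimensions. So there is at most one further initial form of weight at most 39. It exists exactly when (6) is injective.

**Step 2: the further initial form.** From now on, *degree* refers to the auxiliary grading $\deg(x,y,z)=(1,1,2)$. Write
$$F=\tfrac15y^5+G+B+b_4\omega,\qquad B=b_1x^4y^3+b_2y^3z^2+b_3x^3y^4,$$
where $G$ has degree 6. With $r=x^4y+a_1x^3y^2+a_2x^2y^3+a_3xy^4$, we have
$$\begin{aligned}
G_x&=xz^2+a_5y^3z+r,\\
G_z&=z^2+(x^2+a_4y^2)z+a_5xy^3,\\
G_y&=\tfrac15x^5+\tfrac12a_1x^4y+a_2x^3y^2+2a_3x^2y^3+a_4yz^2+3a_5xy^2z.
\end{aligned}$$
Modulo $(G_x,G_z,y^5)$ there are congruences
$$\begin{aligned}
x^2y^3z&\equiv-y^3z^2 &&\text{from } y^3G_z,\\
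xy^2z^2&\equiv-y^2r &&\text{from } y^2G_x,\\
x^3y^2z&\equiv y^2r-a_4xy^4z &&\text{from } xy^2G_z-y^2G_x,\\
x^4yz&\equiv xyr+a_4y^3z^2-a_5x^3y^4+a_5xy^4z &&\text{from } x^2yG_z-xyG_x-a_4y^3G_z.
\end{aligned}$$
Apply them to $5xyG_y$, to $5y^2G_y$, and to
$$D=(z+x^2+a_4y^2)G_x-xzG_z=a_5y^3z^2+a_4a_5y^5z+(z+x^2+a_4y^2)r.$$
The resulting coefficients are as follows.

| monomial | $5xyG_y$ | $5y^2G_y$ | $D$ |
|---|---|---|---|
| $x^6y$ | $1$ | $0$ | $1$ |
| $x^5y^2$ | $\frac52a_1$ | $1$ | $1+a_1$ |
| $x^4y^3$ | $5a_2-5a_4$ | $\frac52a_1$ | $2a_1+a_2+a_4$ |
| $y^3z^2$ | $-15a_5$ | $5a_4$ | $a_4+a_5-a_2$ |
| $x^3y^4$ | $10a_3-5a_1a_4$ | $5a_2$ | $a_2+a_3-a_5+a_1^2+a_1a_4$ |
| $xy^4z$ | $0$ | $15a_5$ | $a_3+a_5-a_1a_4$ |

Put $u=\frac32a_1-1$. The combination $5xyG_y-5uy^2G_y-D$ gives a homogeneous identity of degree 7:
$$5(x-uy)yG_y-pG_x-qG_z=\xi+\varepsilon xy^4z+y^5L. \tag{7}$$
Only the fourth congruence uses multipliers not divisible by $y^2$. Hence
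$$p\equiv z+x^2+xy,\qquad q\equiv-xz-x^2y\pmod{y^2}.$$

Now $\Lambda=yG_y+B'+14b_4\omega$, where $B'=8b_1x^4y^3+8b_2y^3z^2+9b_3x^3y^4$. Define
$$\Omega=5(x-uy)\Lambda-pF_x-qF_z-(\varepsilon xz+yL)F_y.$$
This is $\theta F$ for an operator $\theta\in\mathfrak k'$ with nonzero part of weight 5. By (7),
$$\Omega=\xi+\Omega_8+(\text{terms of degree}\ge9\text{ divisible by }y),$$
where
$$\Omega_8=5(x-uy)B'-pB_x-qB_z-\varepsilon xzG_y-LyG_y.$$
In particular, $\Omega\equiv\xi$ modulo weight at least 40.

If $\xi=0$, the map (6) is not injective, and there is no further initial form. If $\xi\ne0$, the further initial form is that of $\xi$, and (6) is injective. In that case we remove $b_i$ for the least $i$ with $\xi_i\ne0$.

**Step 3: a criterion for removing $\omega$.** By Step 1, $\mathfrak kF$ contains every series of order greater than 44. So $b_4$ can be removed exactly when $\omega\in\mathfrak kF$.

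Suppose an arbitrary operator $\theta$ has $\theta F$ of weight greater than 31. Then $\theta\in\mathfrak k$. Otherwise its lowest part, which kills $F_*$, would be a nonzero multiple of $E-30$. Comparing terms of weight 31 would then give $x^5y\in J_0$, which is false. The condition for removing $b_4$ is therefore $\omega\in J(F)+(F)$.

Consider $Q=S/J(F)$, using ordinary weights in this step. The initial form of $\eta F$ is $x^6y$ modulo $J_0$. So $J(F)$ contains a series $H=x^6y+H_{37}+\cdots$. The weight 37 part $H_{37}$ is divisible by $y^2$. Hence $x^6F_y-y^3H$ has initial form $\frac15x^{11}$ modulo $J_0$.

By (4), the algebra $Q$ is spanned by the 41 monomials
$$y^i\{z,xz,z^2\}\ \ (0\le i\le3),\qquad x^j\ \ (j\le10),\qquad x^jy^i\ \ (j\le5,\ 1\le i\le3).$$
Since $\mu=41$ by Proposition 3.1, they form a basis.

It follows that $x^{10}\ne0$ in $Q$, and that every other monomial of weight at least 50 vanishes. Also $x\omega=-\frac15x^{10}$, by considering $x^5F_y$. Thus
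$$\operatorname{Ann}_Q(\omega)=IQ,\qquad I=(x^2,y,z).$$

The algebra $Q$ is Artinian Gorenstein, so every ideal equals its double annihilator. Hence $\omega\in FQ$ if and only if $\operatorname{Ann}_Q(F)\subset IQ$. Putting $\mathfrak a=J(F)+IF$, we obtain
$$\omega\in J(F)+(F)\iff xF\notin\mathfrak a. \tag{8}$$

Suppose that $\xi\ne0$ and $xF\in\mathfrak a$. Then $\theta F=0$ for an operator with $\theta_0\in x+I$. We showed that $\theta\in\mathfrak k$, and restriction to the $x$-axis shows that $\theta\in\mathfrak k'$. This contradicts the injectivity of (6). So $b_4$ can be removed whenever $\xi\ne0$.

**Step 4: the case $\xi=0$.** We have $x^{10}\in\mathfrak a$, since $y^3\Lambda=\frac15x\omega$ in $Q$. Therefore $\mathfrak a$ contains every monomial of weight at least 45 other than $x^9$.

Multiply $F_x$, $F_z$, $\Lambda$, $zF_y$ by forms of degrees $3,4,2,2$ respectively. This shows that $\mathfrak a$ contains the degree 8 part of the ideal $(G_x,G_z,yG_y,y^4z,y^5)$. From $y^3G_y$, $y^3G_x$ and $xy^3G_z$ we get, modulo $\mathfrak a$,
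$$x^5y^3\equiv-\tfrac52a_1\omega,\qquad xy^3z^2\equiv-\omega,\qquad x^3y^3z\equiv\omega.$$
Consequently
$$\begin{aligned}
5(x-uy)B'&\equiv\big((40-160a_1)b_1-40b_2+45b_3\big)\omega,\\
pB_x&\equiv\big((8-10a_1)b_1+3b_3\big)\omega,\\
qB_z&\equiv2b_2\,\omega.
\end{aligned}$$

Both $zp-G_z$ and $zq+G_x$ are divisible by $y$, so $z(pG_x+qG_z)\in y\cdot(G_x,G_z)$. Since $\xi=0$, multiplying (7) by $z/y$ gives
$$5xzG_y\equiv\varepsilon xy^3z^2\equiv-\varepsilon\omega.$$
Adding the contributions, we find $\Omega\equiv\Omega_8\equiv\xi_4\omega$. By its definition, also $\Omega\equiv-150xF$. Thus
$$-150\,xF\equiv\xi_4\,\omega\pmod{\mathfrak a}.$$
If $\xi_4\ne0$, this shows that $\omega\in J(F)+(F)$. If $\xi_4=0$, then (8) shows that $\omega\notin J(F)+(F)$.

We have now determined every $T_e$. The complements are those prescribed by $(*)$, so Lemma 4.2 gives the normal form (5).

**Proof of Theorem A.** Lemma 2.1 gives the first assertion. Proposition 3.1 and §§4.2–4.6 give the list. Lemmas 4.1 and 4.2 show that, within each row, the only identifications come from the stated diagonal symmetries. Different lengths cannot give isomorphic rings, by Lemma 2.1. The Milnor number separates (3a) from (3b), and separates different values of $m$. ∎

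## 5. Divisorial contractions

**Proof of Theorem B.** The assertion about hyperplane sections is Lemma 2.2.

If $\ell\ge3$, Proposition 3.1 and §4.3 show that $R_{F_\infty}$ is a base and is the only non-isolated one.

If $\ell=1$, then $\Phi=A_1$. By (F4), the singularity is non-isolated exactly when $\gamma=0$. This gives $F=yz$.

Let $\ell=2$. Write the roots of $D_4$ as $\pm2e_i$ and $\pm e_1\pm e_2\pm e_3\pm e_4$. An admissible arc has leading coefficient $h=(c_1,c_2,c_3,0)$ with all $c_i\ne0$. Up to overall sign, at most one of the sums $\pm c_1\pm c_2\pm c_3$ vanishes. So $\Phi_h$ is $A_1$ or $A_2$.

By Lemma 2.3, the cubic part of $F_\gamma$ is an irreducible nodal or cuspidal cubic. After a linear change it is $xy^2+z^3+cxz^2$ with $c\in\{0,1\}$. In either case, its Jacobian ideal contains all monomials of degree at least 4, except possibly $x^j$ and $x^jz$. Successive elimination gives
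$$F=xy^2+P(x,z),$$
where $P$ is a monic cubic in $z$ over $\mathbb C[[x]]$, of multiplicity three.

The singular locus lies in $y=0$. It is positive-dimensional exactly when $P$ has a repeated factor. In that case $P=(z-p)^2(z-q)$ with $p,q\in x\mathbb C[[x]]$. Translating $z$, and multiplying $x$ and $y$ by units, gives $F=xy^2+z(z+x^k)^2$ with $1\le k\le\infty$.

Brown and Wemyss show that each of these rings is the base of a divisorial simple contraction of length 2 [BW2, §§1.6 and 8]. They also show that its contraction algebra is $\operatorname{Jac}(xy^2+x^{2k+1})$, read as $\operatorname{Jac}(xy^2)$ when $k=\infty$. These algebras are pairwise non-isomorphic [BW2, Theorem 1.3]. By Lemma 2.1, so are the rings.

In lengths 1 and 3 the contraction algebras are $\mathbb C[[y]]$ and $\operatorname{Jac}(x^3+xy^3)$ [BW1, Proposition 1.7 and Corollary 1.8]. Contraction algebras of different lengths are non-isomorphic [BW1]. Distinct members of our list therefore have non-isomorphic contraction algebras, which proves the last assertion. ∎
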